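# All Aronszajn trees can be special

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a proper class of supercompact cardinals we construct a model of ZFC in which every Aronszajn tree, at every regular uncountable cardinal, is special. Aronszajn trees exist at the successor of every regular cardinal, and the tree property holds at the successor of every singular cardinal. In particular, the generalized Suslin hypothesis is consistent.

## 1. Introduction

Let $\kappa$ be regular and uncountable. A *$\kappa$-Aronszajn tree* has height $\kappa$, levels of size $<\kappa$, and no cofinal branch. The *tree property* at $\kappa$ says that there is no such tree. A $\mu^+$-Aronszajn tree is *special* if it is a union of $\mu$ antichains, in which case it is not Suslin. $\mathrm{SATP}(\mu^+)$ says that $\mu^+$-Aronszajn trees exist and all are special. The *generalized Suslin hypothesis* (GSH) says that there is no $\kappa$-Suslin tree for any regular uncountable $\kappa$.

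**Previous results.** Baumgartner, Malitz and Reinhardt [4] obtained $\mathrm{SATP}(\aleph_1)$, and Laver and Shelah [10] obtained $\mathrm{SATP}(\aleph_2)$. Golshani and Hayut [6] obtained SATP at all successors of regular cardinals, from a proper class of supercompact cardinals with no inaccessible limit. Susice [15] combined this with $\square_{\mu,2}$ for all regular $\mu$. These results do not cover successors of singular cardinals, and [6] describes the consistency of GSH as an old and major open question.

Magidor and Shelah [12] obtained the tree property at $\aleph_{\omega+1}$. It has since been obtained on intervals of regular cardinals starting at $\aleph_2$ and reaching slightly beyond $\aleph_{\omega^2}$ [13, 5], on countable initial segments of the successors of singulars [7], and on set-sized segments of several cofinalities [1, 2]. Jakob and Poveda [8] made approachability fail at every singular cardinal, which excludes special trees at their successors. They identify the tree property at all successors of singulars as a principal remaining challenge.

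**New results.** We use the same hypothesis as [6].

**Theorem A.** *Assume there is a proper class of supercompact cardinals with no inaccessible limit. There is a ZFC-preserving class forcing extension in which:*

1. *SATP holds at the successor of every regular cardinal;*
2. *the tree property holds at the successor of every singular cardinal;*
3. *every regular uncountable cardinal is a successor.*

*Thus every Aronszajn tree is special, and GSH holds.*

**Theorem B.** *Under the same hypothesis, there is an extension satisfying GCH and the tree property at the successor of every singular cardinal.*

For relative consistency, any proper class of supercompact cardinals suffices: cut the universe at their least inaccessible limit, if there is one. We do not settle the question of [6] whether SATP itself can hold at the successor of a singular.

The use of pairs of conditions comes from [10]. Specializing names for trees, and using the chain condition of squares of quotients, come from [6]. The strategy of first narrowing a tree comes from [12], and identifying conditions modulo bounded differences goes back to [11]. The main new ingredient is Theorem 3.1, which narrows a tree without a special choice of a singular cardinal to collapse. We also give a complete proof of the chain condition, in a strengthened form that applies to taller trees.

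**Standard facts.** "$\mu$-closed" and "$\mu$-directed closed" refer to families of size $<\mu$. Sequences added by forcing are sequences of ordinals. Below, $\mu$ is regular and uncountable.

**(F1)** If $\mathbb A$ is $\mu$-cc and $\mathbb C$ is $\mu$-closed, then $\mathbb A$ stays $\mu$-cc after $\mathbb C$, and $\mathbb C$ adds no ${<}\mu$-sequences over $V^{\mathbb A}$ (Easton's lemma). Moreover, a tree in $V^{\mathbb A}$ with no chain of size $\mu$ acquires none. Indeed, Easton's proof shows that densely many $c\in\mathbb C$ reduce a given name for an ordinal to an $\mathbb A$-name. Reducing the nodes of a new chain along a descending $\mu$-sequence gives an $\mathbb A$-name for a chain.

**(F2)** If $\mathbb C\times\mathbb C$ is $\mu$-cc, then $\mathbb C$ has the $\mu$-approximation property [16, Lemma 2.4]. So it adds no new cofinal branch to a tree whose height has cofinality at least $\mu$.

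**(F3)** For a tree with no uncountable chain, the poset of finite partial specializing functions into $\omega$ is ccc [4].

**(F4)** If $\mu^{<\mu}=\mu$, there is a special $\mu^+$-Aronszajn tree [14].

**(F5)** A class forcing makes every supercompact $\kappa$ indestructible under $\kappa$-directed closed forcing [3]. Forcing of size $<\kappa$ preserves supercompactness (Lévy–Solovay). If $\nu$ is a singular strong limit above a supercompact cardinal, then $2^\nu=\nu^+$ (Solovay; see [9]).

## 2. Specializing at one cardinal

### 2.1. Definitions

All trees have ordinals as nodes and may have several roots. A tree is *$\kappa$-admissible* if its nodes are below $\kappa$, its levels have size $<\kappa$, and it has no chain of size $\kappa$.

For an $\mathbb L$-name $\dot T$ for a tree, define a graph $E=E(\mathbb L,\dot T)$ on the ordinals: $x\mathrel Ey$ if some condition forces that $x,y$ are distinct comparable nodes. Write $E(x)$ for the set of neighbours of $x$. Two sets are *linked* if an edge joins them.

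**Definition 2.1.** Let $\mu$ be regular and uncountable. A poset $\mathbb L$ is *$\mu$-tame* if it is $\mu$-cc and the following hold.

- **(T1)** It stays $\mu$-cc in every set-generic extension that adds no ${<}\mu$-sequences and preserves the $\mu$-cc of all posets of size at most $\mu^{<\mu}$.
- **(T2)** Whenever $\chi$ is regular, $\mathbb L\in N\prec H(\chi)$, $\mu+1\subseteq N$ and ${}^{<\mu}N\subseteq N$, the regular suborder $\mathbb L\cap N$ forces that the square of the quotient is $\mu$-cc.

Every $\mu$-cc poset of size at most $\mu$ is $\mu$-tame.

For the rest of this section, $\mu$ is regular and uncountable, and $\kappa>\mu$ is supercompact.

**Definition 2.2.** A *$(\mu,\kappa)$-specializing iteration* $\langle\mathbb Q_\xi:\xi\le\delta\rangle$ has a set $J\subseteq\delta$ of *coordinates*. For each $\zeta\in J$ we are given a $\mathbb Q_\zeta$-name $\dot{\mathbb L}_\zeta$ for a $\mu$-tame poset and a $\mathbb Q_\zeta*\dot{\mathbb L}_\zeta$-name $\dot T_\zeta$ for a $\kappa$-admissible tree. Let $\dot E_\zeta$ name the associated graph.

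The conditions of $\mathbb Q_\xi$ are the partial functions $p:(J\cap\xi)\times\kappa\to\mu$ of size $<\mu$ such that, for all $\zeta\in J\cap\xi$, we have $p|\zeta\in\mathbb Q_\zeta$ and
$$p(\zeta,x)=p(\zeta,y)\ \Longrightarrow\ p|\zeta\Vdash\neg\,x\mathrel{\dot E_\zeta}y.$$
The order is reverse inclusion.

We view conditions as sets of triples $(\zeta,x,c)$, and $p|I$ consists of the triples with $\zeta\in I$. Induction on coordinates gives the *union principle*:

**(U)** A set $r$ of triples obeying the size restriction is a condition if any two of its triples with the same coordinate lie in a condition contained in $r$.

In particular, directed unions of fewer than $\mu$ conditions are conditions. Any pair $(\zeta,x)$ can be added to the domain of a condition with an unused colour $c$. So every set of fewer than $\mu$ pairs lies in the domain of one member of the generic filter.

Let $\mathbb S$ be a poset of sets of triples satisfying (U). A set $I$ is *adequate* for $\mathbb S$ if for each $s\in\mathbb S$ there is $t\in\mathbb S$ with $s|I\subseteq t=t|I$. Then $s\cup t\in\mathbb S$. Thus $s|I$ is a condition for densely many $s$, and on this dense set restriction is a projection onto $\mathbb S|I=\{t\in\mathbb S:t=t|I\}$.

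Let $\mathbb S^{n,I}$ be the poset of $n$-tuples of conditions that agree on $I$. If $\dot{\mathbb C}$ names the quotient of $\mathbb S$ over $\mathbb S|I$, then
$$\mathbb S^{n,I}\simeq(\mathbb S|I)*\dot{\mathbb C}^{\,n}.\tag{1}$$
Indeed, the tuples with $s_1|I\in\mathbb S$ are dense, and on them $\vec s\mapsto(s_1|I,\vec s)$ is a dense embedding.

**Theorem 2.3.** *Let $\mathbb Q=\mathbb Q_\delta$ be a $(\mu,\kappa)$-specializing iteration.*

*(a) $\mathbb Q$ is $\kappa$-cc, and so is $\mathbb Q^{2,I}$ for every adequate $I$.*

*(b) Let $\dot{\mathbb L}$ be a $\mathbb Q$-name for a $\mu$-tame poset, let $\tau\ge\kappa$ be regular, and let $\dot T$ be a $\mathbb Q*\dot{\mathbb L}$-name for a tree with no chain of size $\tau$. Then $\mathbb Q$ forces that there is no sequence $\langle Y_\alpha:\alpha<\tau\rangle$ of pairwise linked sets of size $<\mu$ such that $\mathbb L$ forces each $Y_\alpha$ to contain no node of height $<\alpha$.*

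### 2.2. Pairs of conditions

Take a regular $\chi$ with all the data in $H(\chi)$, and a normal fine measure $U$ on $P_\kappa(H(\chi))$. Let $j:V\to M$ and $j_2:V\to M_2$ be the ultrapowers by $U$ and $U\otimes U$. The two coordinate projections induce elementary embeddings $i_0,i_1:M\to M_2$ with $i_0j=i_1j=j_2$. All these maps act pointwise on sets of size $<\kappa$. Also,
$$i_0(a)=i_1(b)\ \Longrightarrow\ a=b\in\operatorname{ran}j,\tag{2}$$
since $f(u)=g(v)$ for $U\otimes U$-almost all $(u,v)$ makes both functions almost everywhere constant.

The *root* of $p\in j(\mathbb Q_\xi)$ is $\operatorname{rt}(p)=\{a:j(a)\in p\}$. It need not be a condition. Put
$$\mathbb F_\xi=\{(p_0,p_1)\in j(\mathbb Q_\xi)^2:\operatorname{rt}(p_0)=\operatorname{rt}(p_1)\}.$$
Such a pair is *good* if $i_0(p_0)\cup i_1(p_1)\in j_2(\mathbb Q_\xi)$. Both $\mathbb F_\xi$ and the set of good pairs are closed under increasing unions of length $<\mu$.

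We shall repeatedly *close off* in the following way. Suppose each pair has fewer than $\mu$ tasks, each arising from finitely many of its triples. Suppose each task can be fulfilled by extending the pair, and then stays fulfilled. Then the pairs that fulfil all their own tasks form a dense set, closed under increasing unions of length $<\mu$.

We will prove by induction on $\xi\le\delta$:

**(A$_\xi$)** The good pairs are dense in $\mathbb F_\xi$.

In Lemmas 2.4–2.7 we assume (A$_\xi$) and write $\mathbb Q=\mathbb Q_\xi$ and $\mathbb F=\mathbb F_\xi$.

**Lemma 2.4.** *$\mathbb Q$ is $\kappa$-cc, so $j:\mathbb Q\to j(\mathbb Q)$ is a complete embedding. If $\dot{\mathbb R}$ names its quotient, then $\mathbb F\simeq\mathbb Q*(\dot{\mathbb R}\times\dot{\mathbb R})$. The generic corresponding to $G*(H_0\times H_1)$ is $\mathbb F\cap(H_0\times H_1)$, and it generates $H_0\times H_1$.*

*Proof.* Given $\vec p=\langle p_\alpha:\alpha<\kappa\rangle$ in $\mathbb Q$, let $p=j(\vec p)_\kappa$. The pair $(p,p)$ has a good extension. So the terms of $j_2(\vec p)$ at the distinct indices $i_0(\kappa),i_1(\kappa)$ are compatible. By elementarity, two terms of $\vec p$ are compatible.

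For $p\in j(\mathbb Q)$, let $\pi(p)$ be the least $b\in\mathrm{RO}(\mathbb Q)$ with $p\le j(b)$. Put
$$\mathbb F^\circ=\{(p_0,p_1):\pi(p_0)\wedge\pi(p_1)\ne0\}.$$
The map $(p_0,p_1)\mapsto(\pi(p_0)\wedge\pi(p_1),p_0,p_1)$ embeds $\mathbb F^\circ$ densely in $\mathrm{RO}(\mathbb Q)*(\dot{\mathbb R}\times\dot{\mathbb R})$. It suffices to show that $\mathbb F$ and $\mathbb F^\circ$ are both dense in their union.

A good pair lies in $\mathbb F^\circ$, because $i_0(p_0)\cup i_1(p_1)\le j_2(\pi(p_0)\wedge\pi(p_1))$. So every member of $\mathbb F$ extends into $\mathbb F^\circ$.

Conversely, given $(p_0,p_1)\in\mathbb F^\circ$, take $G$ with $p_0,p_1\in\mathbb R$. Choose $t\in G$ whose domain includes the domains of both roots. As $p_0,p_1$ are compatible with $j(t)$, both roots are contained in $t$. Extend each $p_e$ within $\mathbb R$ to contain $j(t)$, and repeat $\omega$ times. The resulting sequence is in $V$, and its two unions have the same root. ∎

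**Lemma 2.5.** *For $\zeta\in J\cap\xi$ and $\gamma<\kappa$, it is forced that there are fewer than $\kappa$ sets $E_\zeta(x)\cap\gamma$ with $x<\kappa$.*

*Proof.* Work after forcing with $\mathbb Q_\zeta$. There $\kappa$ is regular and $\eta^{<\mu}<\kappa$ for all $\eta<\kappa$.

Let $\dot C(x)$ be an $\mathbb L_\zeta$-name for the set of $z<\gamma$ such that $z,x$ are distinct comparable nodes. It is forced that there are fewer than $\kappa$ sets $C(x)$. Indeed, if $\alpha$ exceeds the heights of all nodes in $\gamma$, then for $x$ above level $\alpha$ the set $C(x)$ depends only on the predecessor of $x$ on that level. By the chain condition, there is $\beta<\kappa$ such that every $\dot C(x)$ is forced to equal some $\dot C(y)$ with $y<\beta$.

The Boolean values $c_{zy}=\|z\in\dot C(y)\|$, for $z<\gamma$ and $y<\beta$, generate a complete subalgebra $\mathbb B$ of size $<\kappa$. Let $d_{xy}$ be the least element of $\mathbb B$ above
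$$\|\,y\text{ is least with }\dot C(y)=\dot C(x)\,\|.$$
For fixed $x$, fewer than $\mu$ of these are nonzero. So there are fewer than $\kappa$ sequences $\langle d_{xy}:y<\beta\rangle$. Finally, for $z<\gamma$, we have $z\mathrel{E_\zeta}x$ if and only if $d_{xy}\wedge c_{zy}\neq0$ for some $y$. ∎

We do not claim that $\mathbb R$ is $\mu$-closed. The next lemma serves instead.

**Lemma 2.6.** *Every $\mu$-tame poset of $V[G]$ is $\mu$-cc in $V[G][H_0\times H_1]$.*

*Proof.* The forcing $\mathbb F$ adds no ${<}\mu$-sequences. By (T1), it suffices to treat a $\mathbb Q$-name $\dot{\mathbb A}$ for a $\mu$-cc poset on a subset of a fixed ordinal below $\kappa$.

Take $N\prec H(\chi)$ of size $<\kappa$, containing the data, such that $\gamma=N\cap\kappa$ is an ordinal of cofinality $\omega$. Members of $N$ of size $<\kappa$ are subsets of $N$. Let $\langle\gamma_n:n<\omega\rangle$ increase to $\gamma$. For $f=(p_0,p_1)\in\mathbb F$, put $\sigma(f)=\operatorname{rt}(p_0)\cap N$. Give $f$ these tasks:

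1. Any two triples of $\sigma(f)$ must lie in a condition contained in $\sigma(f)$.
2. For $(j(\zeta),x,c)\in p_e$ with $\zeta\in N$, and for $n<\omega$, there must be $(\zeta,\bar x,c)\in\sigma(f)$ such that
$$p_e|j(\zeta)\Vdash j(\dot E_\zeta)(x)\cap\gamma_n=j(\dot E_\zeta)(\bar x)\cap\gamma_n.$$

To see that these can be fulfilled, force below $f$ and use Lemma 2.4. For the first task, $N$ contains a maximal antichain of conditions defined at the two relevant pairs. Its member $s\in G$ is a subset of $N$ and contains both triples, and $j(s)\in H_0$.

For the second task, Lemma 2.5 and the $\kappa$-cc give $\beta<\kappa$ for which it is forced that every $x<\kappa$ has the same colour at $\zeta$, and the same neighbours below $\gamma_n$, as some $\bar x<\beta$. We may take $\beta\in N$. Applying $j$ gives a suitable $\bar x<\beta$ for our $x<j(\kappa)$, as witnessed by a condition in $H_e$.

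Let $\mathbb F'$ be the dense set obtained by closing off, and let $\mathbb D=\sigma[\mathbb F']$. By (U), $\mathbb D\subseteq\mathbb Q$.

We claim that $\sigma:\mathbb F'\to\mathbb D$ is a projection. Suppose $f=(p_0,p_1)\in\mathbb F'$ and $\sigma(f)\subseteq t\in\mathbb D$. Each $p_e\cup j(t)$ is a function. We check by induction on coordinates that it is a condition. The only new requirements concern triples $(j(\zeta),x,c)\in p_e$ and $(\zeta,z,c)\in t$. Choose $n$ with $z<\gamma_n$, and take $\bar x$ from the second task. Both $z$ and $\bar x$ have colour $c$ in $t$, so $j(t|\zeta)$ forces that they are not adjacent. Together with $p_e|j(\zeta)$, it forces that $z$ and $x$ are not adjacent. Thus $(p_0\cup j(t),p_1\cup j(t))\in\mathbb F$, and extending this pair into $\mathbb F'$ proves the claim.

Put $g=N\cap\bigcup G$. The induced generic on $\mathbb D$ is $\{t\in\mathbb D:t\subseteq g\}$, and its union is $g$. Hence $V[G][H_0\times H_1]$ is an extension of $V[g]$ by
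$$\{f\in\mathbb F':\sigma(f)\subseteq g\}.$$
This poset is $\mu$-closed, because $\sigma$ commutes with increasing unions.

Finally, $\mathbb A\in V[g]$. Each atomic fact about it is decided by a maximal antichain in $N$, and a member $s$ of that antichain is in $G$ exactly when $s\subseteq g$. Since $V[g]\subseteq V[G]$, the poset $\mathbb A$ is $\mu$-cc in $V[g]$. Apply (F1). ∎

Let $\dot{\mathbb L},\tau,\dot T$ be as in Theorem 2.3(b), for the present $\mathbb Q$, and let $\dot E$ name the graph. A condition $p\in j(\mathbb Q)$ *makes $x$ high* if $(p,1)$ forces that $x$ is not a node of $j(\dot T)$ of height below $\sup j[\tau]$. A pair $(p_0,p_1)$ *separates* $x_0,x_1$ if every $r\in j_2(\mathbb Q)$ containing $i_0(p_0)\cup i_1(p_1)$ forces that $i_0(x_0),i_1(x_1)$ are not $j_2(\dot E)$-adjacent.

**Lemma 2.7.** *If $(p_0,p_1)\in\mathbb F$ and each $p_e$ makes $x_e$ high, then some extension in $\mathbb F$ separates $x_0,x_1$.*

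*Proof.* Force below the pair, obtaining $V'=V[G][H_0\times H_1]$ and lifts $j:V[G]\to M[H_e]$. By Lemma 2.6, $\mathbb L$ is $\mu$-cc in $V'$. Let $L$ be $\mathbb L$-generic over $V'$. In $V'[L]$, the cardinal $\mu$ is regular and $\operatorname{cf}(\tau)\ge\mu$.

The model $j[H(\chi)^{V[G]}]$ belongs to $M[H_e]$, includes $\mu+1$, and is closed there under ${<}\mu$-sequences. By (T2) for $j(\mathbb L)$, the quotient $\mathbb C_e=j(\mathbb L)/j[L]$ has $\mu$-cc square in $M[H_e][L]$.

This quotient forces that
$$\dot b_e=\{z\in T:j(z)<_{j(\dot T)}x_e\}$$
is a downward closed chain in $T$. Let $A_e$ be the set of nodes that some condition of $\mathbb C_e$ forces into $\dot b_e$. By (F2) and the $\mu$-cc, $A_e$ is covered by a set of nodes of height bounded below $\tau$, together with fewer than $\mu$ branches of length $\tau$ lying in $M[H_e][L]$.

No branch of length $\tau$ lies in both models. By mutual genericity it would belong to
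$$V[G][L][H_0]\cap V[G][L][H_1]=V[G][L],$$
where $T$ has none. Distinct branches have bounded intersection, so the heights in $A_0\cap A_1$ are bounded below $\tau$. As $\mathbb L$ is $\mu$-cc in $V'$, there is one $\alpha<\tau$ such that $A_0\cap A_1$ misses level $\alpha$ for every $L$.

For an ordinal $z$, let $a_z$ be the Boolean value of "$z\in A_0$ and $z$ has height $\alpha$". The algebra $\mathrm{RO}(\mathbb L)$ is the same in $V[G]$, $M[H_e]$ and $V'$, by the $\mu$-cc and the absence of new ${<}\mu$-sequences. So $a_z\in V[G]$.

In $M[H_e]$, let $S_e$ be the set of possible predecessors of $x_e$ of height $j(\alpha)$. It has size $<\mu$, so $S_e\in M$. Put $Z=\{z:j(z)\in S_0\cap S_1\}$, and choose $\mathbb Q$-names $\dot a_z$ for $z\in Z$. This sequence of names is in $V$. By the choice of $\alpha$, some $(q_0,q_1)\le(p_0,p_1)$ in the $\mathbb F$-generic is such that $(q_e,1)$ forces:

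- any predecessor of $x_e$ of height $j(\alpha)$ belongs to $S_e$;
- if this predecessor is $j(z)$ with $z\in Z$, then $j(\dot a_z)$ belongs to the generic ultrafilter when $e=0$, and does not when $e=1$.

Suppose that $i_0(x_0),i_1(x_1)$ are comparable nodes in a $j_2(\mathbb Q*\dot{\mathbb L})$-extension whose generic contains $i_0(q_0)$ and $i_1(q_1)$. Both nodes lie above level $j_2(\alpha)$, so they have a common predecessor $w$ on that level. By (2),
$$w\in i_0[S_0]\cap i_1[S_1]=j_2[Z].$$
Write $w=j_2(z)$. Then $j_2(\dot a_z)$ both belongs and does not belong to the generic ultrafilter. This contradiction shows that $(q_0,q_1)$ separates $x_0,x_1$. ∎

### 2.3. Proof of Theorem 2.3

Assume (A$_\zeta$) for all $\zeta<\xi$. Give $(p_0,p_1)\in\mathbb F_\xi$ the following tasks. Whenever $(j(\zeta),x_e)\in\operatorname{dom}p_e$ and $x_e\ge\kappa$ for $e=0,1$, the pair $(p_0|j(\zeta),p_1|j(\zeta))$ must separate $x_0,x_1$ with respect to $\dot E_\zeta$.

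These $x_e$ are high for $\tau=\kappa$. Indeed, by the $\kappa$-cc, for each $\alpha<\kappa$ the nodes of $\dot T_\zeta$ below level $\alpha$ are forced to lie below a fixed $\beta<\kappa$, and $j$ fixes $\alpha$ and $\beta$. So Lemma 2.7 fulfils the task in $\mathbb F_\zeta$. Taking the union with $(p_0,p_1)$ fulfils it in $\mathbb F_\xi$.

A pair fulfilling all its tasks is good. To see this, consider $u_e\in p_e$ such that $i_0(u_0)$ and $i_1(u_1)$ have the same coordinate. By (2), $u_e=(j(\zeta),x_e,c_e)$ for some $\zeta$. If some $x_e<\kappa$, then $u_e\in\operatorname{ran}j$. Equality of the roots then puts both images in $i_{1-e}(p_{1-e})$. Otherwise $i_0(x_0)\ne i_1(x_1)$ by (2), and separation supplies the required non-adjacency. Induction on coordinates shows that $i_0(p_0)\cup i_1(p_1)$ is a condition. This proves (A$_\xi$) for every $\xi\le\delta$.

*Part (a).* The first assertion is Lemma 2.4. Let $I$ be adequate. Each $H_e$ is generated by conditions whose restriction to $j(I)$ is a condition. Closing off and using (U), we find densely many good pairs $(p_0,p_1)$ for which both $p_e|j(I)$ are conditions.

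Given a $\kappa$-sequence in $\mathbb Q^{2,I}$, let $(p,p')$ be the term at $\kappa$ of its $j$-image. Start with the two members $(p_0,p_1)=(p,p)$ and $(p'_0,p'_1)=(p',p')$ of $\mathbb F$. Extend the first into the dense set just described, and add the new $p_e|j(I)$ to $p'_e$. The second pair remains in $\mathbb F$, and $p_e,p'_e$ again agree on $j(I)$. Exchange the roles of the two pairs and repeat $\omega$ times. Both limit pairs are good. Therefore
$$\bigl(i_0(p_0)\cup i_1(p_1),\ i_0(p'_0)\cup i_1(p'_1)\bigr)\in j_2(\mathbb Q^{2,I})$$
extends both $i_0(p,p')$ and $i_1(p,p')$. By elementarity, the original sequence has two compatible terms.

*Part (b).* Suppose $s$ forces that $\dot{\vec Y}$ is such a sequence. Put $\gamma=\sup j[\tau]$. Then $\gamma<j(\tau)$ and $\gamma\notin\operatorname{ran}j$. Choose $p\le j(s)$ forcing $j(\dot{\vec Y})_\gamma=Y$ for some $Y\in M$. It makes every member of $Y$ high. Applying Lemma 2.7 fewer than $\mu$ times, extend $(p,p)$ to a good pair $(p_0,p_1)$ separating all $x_0,x_1\in Y$. Then $i_0(p_0)\cup i_1(p_1)$ extends $j_2(s)$. It forces that the terms of $j_2(\dot{\vec Y})$ at the distinct indices $i_0(\gamma),i_1(\gamma)$ are not linked, a contradiction. ∎

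## 3. Narrowing a tree

For a fixed cardinal $\nu$, let $\Lambda_\alpha$ denote the ordinal interval $[\nu\cdot\alpha,\nu\cdot(\alpha+1))$.

**Theorem 3.1.** *Suppose $\theta=\operatorname{cf}(\nu)<\mu<\kappa<\nu$, where $\mu$ is regular, $\kappa$ is supercompact, and $\nu^{<\theta}=\nu$. Put $\lambda=\nu^+$. Let $\mathbb Q$ be $\mu$-closed and $\kappa$-cc, and let $\dot{\mathbb L}$ name a $\mu$-cc poset. Suppose $\mathbb Q*\dot{\mathbb L}$ forces that $\dot T$ is either empty or a tree with levels $\Lambda_\alpha$ $(\alpha<\lambda)$, and does not force it to be empty.*

*Then, for some $\eta<\nu$, some condition of $\mathbb Q$ forces that there are pairwise $E(\mathbb L,\dot T)$-linked sets*
$$Y_\alpha\subseteq\bigcup_{\alpha\le\beta<\lambda}\Lambda_\beta,\qquad |Y_\alpha|\le\eta\qquad(\alpha<\lambda).$$

*Proof.* Let $j:V\to M$ witness that $\kappa$ is $\lambda$-supercompact, and fix $x$ in the interval $j(\vec\Lambda)_{\sup j[\lambda]}$. Let $\dot S_\alpha$ be a $j(\mathbb Q)$-name for the set of $w\in j(\Lambda_\alpha)$ that some condition of $j(\dot{\mathbb L})$ forces to lie below $x$. It is forced to have size $<\mu$, so densely many conditions decide it. Work below a condition $p_0\in j(\mathbb Q)$ forcing that all $\dot S_\alpha$ are nonempty.

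**Claim.** There are $p\le p_0$, a cardinal $\eta\in[\kappa,\nu)$, and sets $X_\alpha\subseteq\Lambda_\alpha$ of size at most $\eta$, such that $p\Vdash\dot S_\alpha\cap j(X_\alpha)\ne\emptyset$ for every $\alpha<\lambda$.

Suppose not. For every $p$ and $\eta$, there is then $\alpha=\alpha(p,\eta)$ with this property: for each $X\subseteq\Lambda_\alpha$ of size at most $\eta$, some $q\le p$ forces $\dot S_\alpha\cap j(X)=\emptyset$.

We first show that these $q$ can all be chosen from one set $D(p,\eta)$ of size at most $\eta^+$. Call $w$ *small* if $w\in j(X)$ for some $X\subseteq\Lambda_\alpha$ of size at most $\eta$. By recursion on $\xi<\eta^+$, choose $q_\xi\le p$, sets $S^\xi$, and pairwise disjoint $Z_\xi\subseteq\Lambda_\alpha$ of size at most $\eta$, as follows. First arrange
$$q_\xi\Vdash\dot S_\alpha=S^\xi,\qquad S^\xi\cap j\Bigl(\bigcup_{\xi'<\xi}Z_{\xi'}\Bigr)=\emptyset.$$
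Then choose $Z_\xi$, disjoint from its predecessors, so that $j(Z_\xi)$ contains all small members of $S^\xi$. Any $X$ of size at most $\eta$ is disjoint from some $Z_\xi$. Since every member of $j(X)$ is small, $S^\xi\cap j(X)=\emptyset$. So $D(p,\eta)=\{q_\xi:\xi<\eta^+\}$ works.

Using $\nu^{<\theta}=\nu$, choose a set $P$ of at most $\nu$ conditions below $p_0$ such that:

- $p_0\in P$;
- $D(p,\eta)\subseteq P$ for all $p\in P$ and all cardinals $\eta\in[\kappa,\nu)$;
- every descending sequence in $P$ of length $<\theta$ has a lower bound in $P$.

Choose $\beta<\lambda$ above all $\alpha(p,\eta)$ with $p\in P$. Write $\Lambda_\beta=\bigcup_{i<\theta}C_i$, where $|C_i|\le\eta_i$ for cardinals $\eta_i\in[\kappa,\nu)$.

We construct a descending sequence $\langle p_i:i<\theta\rangle$ in $P$, taking lower bounds at limits. Given $p_i$, put $\alpha=\alpha(p_i,\eta_i)$. Let $X$ consist of the $z\in\Lambda_\alpha$ that some condition of $\mathbb Q*\dot{\mathbb L}$ forces to lie below a member of $C_i$. By the $\kappa$-cc, $|X|\le\eta_i$. Choose $p_{i+1}\in D(p_i,\eta_i)$ forcing $\dot S_\alpha\cap j(X)=\emptyset$. A member of $S_\beta\cap j(C_i)$ would have a possible predecessor in $S_\alpha\cap j(X)$. Hence
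$$p_{i+1}\Vdash\dot S_\beta\cap j(C_i)=\emptyset.$$

Since $\theta<\mu$, the whole sequence has a lower bound in $j(\mathbb Q)$. Since $\theta<\kappa$, we have $j(\Lambda_\beta)=\bigcup_{i<\theta}j(C_i)$. So that lower bound forces $\dot S_\beta=\emptyset$. This contradiction proves the claim.

Let $H\ni p$ be generic for $j(\mathbb Q)$. By the $\kappa$-cc, $G=j^{-1}[H]$ is generic for $\mathbb Q$, and $j$ lifts to $V[G]\to M[H]$.

If $B\in V[G]$ is a subset of $\lambda$ of size $\mu$, then two of the sets $X_\alpha$ with $\alpha\in B$ are linked. Indeed, for each $\alpha\in B$, some condition of $j(\mathbb L)$ forces a member of $j(X_\alpha)$ to lie below $x$. Two of these conditions are compatible. So two sets $j(X_\alpha)$ are linked, and elementarity applies.

In $V[G]$, recursively choose $B_\alpha\subseteq\lambda$ as follows. Among the indices that are at least $\alpha$ and above all earlier $B_{\alpha'}$, take a maximal set for which the corresponding $X_\beta$ are pairwise unlinked. Then $0<|B_\alpha|<\mu$. Put $Y_\alpha=\bigcup_{\beta\in B_\alpha}X_\beta$. By maximality, $Y_\alpha$ is linked to every $X_\beta$ with $\beta$ above $B_\alpha$, and hence to every later $Y_{\alpha'}$. ∎

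## 4. The global forcing

### 4.1. Definition

By (F5), assume that the given supercompact cardinals are indestructible. We also assume global choice, which can be forced without adding sets.

Let $\mathcal K$ consist of these cardinals together with $\omega_1$. Every limit point $\nu$ of $\mathcal K$ is a singular strong limit, and $2^\nu=\nu^+$. For $\kappa\in\mathcal K$, let $\hat\kappa$ be the least limit point above $\kappa$. Define $\kappa^-$ as follows:

- $\omega_1^-=\omega$.
- If $\kappa$ has a predecessor in $\mathcal K$, let $\kappa^-$ be that predecessor. We say $\kappa$ has *successor type*.
- Otherwise let $\kappa^-=(\sup(\mathcal K\cap\kappa))^+$. We say $\kappa$ has *limit type*.

Fix pairwise disjoint sets $J_\kappa\subseteq[\hat\kappa,\hat\kappa^+)$. Members of $J_\kappa$ are *coordinates of grade $\kappa$*. For a limit point $\nu$, the coordinates of grade below $\nu$ are exactly those below $\nu^+$.

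We define $\mathbb P_\delta$ by recursion. At each $\zeta\in J_\kappa$ we choose a $\mathbb P_\zeta$-name $\dot T_\zeta$ for a $\kappa$-admissible tree. The sets $J_\kappa$ and these names are arbitrary until Section 5.

For a set $p$ of triples, let $p^{>\rho}$ and $p^{\le\rho}$ be its parts of grade $>\rho$ and $\le\rho$. A condition in $\mathbb P_\delta$ is a function $p$, viewed as a set of triples $(\zeta,x,c)$ with $\zeta<\delta$ a coordinate, such that:

- **(P1)** For each $\kappa\in\mathcal K$, it has fewer than $\kappa^-$ triples of grade $\kappa$, and these satisfy $x<\kappa$ and $c<\kappa^-$.
- **(P2)** $p|\zeta\in\mathbb P_\zeta$ for all $\zeta<\delta$.
- **(P3)** Suppose $\zeta\in J_\kappa$ and $p(\zeta,x)=p(\zeta,y)$. Then for **every** $\rho\in\{0\}\cup(\mathcal K\cap\kappa)$, the condition $(p|\zeta)^{>\rho}$ forces in $\mathbb P_\zeta$ that $x,y$ are not distinct comparable nodes of $\dot T_\zeta$.

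The order is reverse inclusion. Since $(p^{>\rho})^{>\rho'}=p^{>\max(\rho,\rho')}$, induction shows that $p^{>\rho}$ is a condition whenever $p$ is and $\rho\in\mathcal K$. So (P3) makes sense.

The union principle (U) holds, with (P1) as the size restriction, again by induction on coordinates. Hence $p\mapsto p|\zeta$ and $p\mapsto p^{>\kappa}$ are projections onto the regular suborders $\mathbb P_\zeta$ and $\mathbb P_\delta^{>\kappa}=\{p\in\mathbb P_\delta:p=p^{>\kappa}\}$. The poset $\mathbb P_\delta^{>\kappa}$ is $\kappa$-directed closed, and so is its quotient over each $\mathbb P_\zeta^{>\kappa}$. At $\zeta\in J_\kappa$, the generic gives a total function $F_\zeta:\kappa\to\kappa^-$ specializing $T_\zeta$.

Write $G_\delta$ and $G_\delta^{>\kappa}$ for the generics. The quotient of $\mathbb P_\delta$ over $G_\delta^{>\kappa}$ is equivalent to
$$\mathbb S^\kappa_\delta=\{p^{\le\kappa}:p\in\mathbb P_\delta,\ p^{>\kappa}\in G_\delta^{>\kappa}\},$$
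ordered by reverse inclusion. Its conditions have size $<\kappa$, and are finite if $\kappa=\omega_1$. It satisfies (U), because any fewer than $\kappa$ members of $G_\delta^{>\kappa}$ have a common extension in that filter.

### 4.2. The chain condition

For $\delta\ge\hat\kappa$, a *$(\kappa,\delta)$-model* is an extension of some $V[G_\delta^{>\kappa}]$ by a $\kappa$-directed closed set forcing. It is also a $(\kappa,\zeta)$-model whenever $\hat\kappa\le\zeta\le\delta$. If $\kappa>\omega_1$, then $\kappa$ is supercompact in it.

**Proposition 4.1.** *In every $(\kappa,\delta)$-model $W$, the poset $\mathbb S^\kappa_\delta$ is $\kappa$-tame. If $\kappa$ has successor type and $\mu=\kappa^-$, then in $W$*
$$\mathbb S^\kappa_\delta\simeq\mathbb Q_\delta*\dot{\mathbb S}^{\mu}_\delta,$$
*where $\mathbb Q_\delta$ is a $(\mu,\kappa)$-specializing iteration.*

*Proof.* We use induction on $\kappa$ and, for fixed $\kappa$, on $\delta$. Write $\mathbb S_\zeta=\mathbb S^\kappa_\zeta$ and $\mathbb S=\mathbb S_\delta$.

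For $\zeta\in J_\kappa\cap\delta$, the poset $\mathbb S_\zeta$ is $\kappa$-cc in $V[G_\zeta^{>\kappa}]$, and $W$ is a $\kappa$-closed extension of that model. By (F1), $\dot T_\zeta$ is still an $\mathbb S_\zeta$-name for a $\kappa$-admissible tree over $W$.

In $W$, let $N$ be as in (T2) for $\mathbb S$ and $\kappa$, and put $I=N\cap\delta$. For $s\in\mathbb S$ we have $s|I=s\cap N\in N$. By elementarity $I$ is adequate, and $\mathbb S\cap N=\mathbb S|I$. We shall prove
$$\mathbb S^{2,I}\text{ is }\kappa\text{-cc for every such }I.\tag{3}$$

First we check that this suffices. Taking $N=H(\chi)$ for large $\chi$ shows that $\mathbb S$ is $\kappa$-cc. Then (1) and (3) give (T2).

For (T1), let $\langle s_\alpha:\alpha<\kappa\rangle$ lie in an extension of the kind described there. Thin it out so that the sets of coordinates used form a $\Delta$-system with root $R$. Then $R\in W$. Choose $N\in W$ as above, of size $\kappa^{<\kappa}$, with $R\subseteq N$. Choose $t_\alpha\in\mathbb S|I$ containing $s_\alpha|I$. The poset $\mathbb S|I$ remains $\kappa$-cc, so some $t\in\mathbb S|I$ extends $t_\alpha$ and $t_\beta$ with $\alpha\ne\beta$. By (U), $t\cup s_\alpha\cup s_\beta$ is a condition. This gives (T1).

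It remains to prove (3).

**Case 1: $\kappa=\omega_1$.** We show by induction on $\zeta\le\delta$ that $\mathbb S_\zeta^{n,I}$ is ccc for all $n\ge1$. Limit stages follow from the $\Delta$-system lemma and (U).

Let $\zeta\in J_{\omega_1}$. By (1), forcing with $\mathbb S_\zeta^{n,I}$ adds a generic for $\mathbb S_\zeta|I$ and $n$ mutually generic filters for the quotient. This gives $n$ interpretations $T^1,\dots,T^n$ of $\dot T_\zeta$. Over any one of these filters, the product of the other $n-1$ quotients has ccc square, by the induction hypothesis for $2n-1$. By (F2), no $T^e$ acquires an uncountable chain.

Let $\mathbb B^e$ be the finite specialization poset of $T^e$, regarding the countable ordinals outside $T^e$ as isolated nodes. If $\zeta\notin I$, the next step forces with $\prod_e\mathbb B^e$. This is ccc by (F3), applied to the disjoint union of the trees.

If $\zeta\in I$, the next step forces with $\bigcap_e\mathbb B^e$. By adequacy and density, each $f\in\mathbb B^e$ is contained in the $\zeta$-th coordinate of some $t\in\mathbb S|I$ with $t|\zeta$ in the common generic. So all $\mathbb B^e$ are equal, and (F3) applies again.

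**Case 2: $\kappa$ has successor type.** Put $\mu=\kappa^-$ and $\mathbb Q_\zeta=\{s\in\mathbb S_\zeta:s=s^{>\mu}\}$. This is the quotient of $\mathbb P_\zeta^{>\mu}$ over $G_\zeta^{>\kappa}$. It is $\mu$-closed, and $\mathbb S_\zeta\simeq\mathbb Q_\zeta*\dot{\mathbb S}^\mu_\zeta$.

For $\hat\kappa\le\zeta\le\delta$, an extension of $W$ by $\mathbb Q_\zeta$ is a $(\mu,\zeta)$-model. Indeed, $\hat\mu=\hat\kappa$, and the forcing leading from $V[G_\zeta^{>\kappa}]$ to $W$ remains $\mu$-directed closed after $\mathbb Q_\zeta$. By induction, $\dot{\mathbb L}_\zeta=\dot{\mathbb S}^\mu_\zeta$ is forced to be $\mu$-tame.

With these names, $\langle\mathbb Q_\zeta:\zeta\le\delta\rangle$ satisfies Definition 2.2. The requirement there follows from (P3) with $\rho=\mu$. Conversely, each instance of it at $\zeta$ is true in $V[G_\zeta^{>\kappa}]$, and so is forced by a member of $G_\zeta^{>\kappa}$. For a given $q$, one $g\in G_\delta^{>\kappa}$ serves for all its fewer than $\mu$ instances. Then $g\cup q$ satisfies (P3).

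The set $I$ is adequate for $\mathbb Q_\delta$, since we may replace a witness $t$ by $t^{>\mu}$.

Now let $\langle(s_\alpha,s'_\alpha):\alpha<\kappa\rangle$ be a sequence in $\mathbb S^{2,I}$. Since $\kappa$ is inaccessible, a $\Delta$-system argument lets us assume that any two $s_\alpha$ agree on every coordinate of grade $<\kappa$ that both use, and likewise for the $s'_\alpha$. By Theorem 2.3(a), the grade-$\kappa$ parts of two pairs, with indices $\alpha\ne\beta$, have a common extension $(r,r')\in\mathbb Q_\delta^{2,I}$. By (U),
$$(r\cup s_\alpha\cup s_\beta,\ r'\cup s'_\alpha\cup s'_\beta)\in\mathbb S^{2,I}.$$

**Case 3: $\kappa$ has limit type.** Write $\mu=\kappa^-=\nu^+$. The coordinates of grade $<\kappa$ give the poset $\mathbb O=\mathbb P_\mu$, of size at most $2^\nu=\mu$. In this case $\rho,\rho'$ range over $\{0\}\cup(\mathcal K\cap\nu)$.

For $u,v\in\mathbb O$, let $v\le^*u$ mean that $v^{>\rho}\supseteq u^{>\rho}$ for some $\rho$. Put $\mathbb O^*=(\mathbb O,\le^*)$. We need two observations.

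(i) If $v\le^*u$, then for large $\rho$ the set $u\cup v^{>\rho}$ is a condition that extends $u$ and is $\le^*$-equivalent to $v$. Hence each inclusion $\mathbb O^{>\rho'}\to\mathbb O^*$ is a projection.

(ii) If $p\in\mathbb P_\delta$ and $v\le^*p|\mu$, then replacing $p|\mu$ by $v$ gives a condition $p'$. Indeed, each $(p')^{>\rho}$ contains $p^{>\rho'}$ for large $\rho'$, so (P3) follows by induction on coordinates.

By (i), an $\mathbb O$-generic $O$ over $W$ induces the $\mathbb O^*$-generic
$$O^*=\{u:u^{>\rho}\in O\text{ for some }\rho\},$$
which belongs to every $W[O^{>\rho}]$. So $W^*=W[O^*]$ has no new ${<}\nu$-sequences. As $\nu$ is singular, it has no new ${<}\mu$-sequences. By (F5), $\kappa$ is supercompact in $W^*$.

We claim that the quotient $\mathbb L=(O^*,\supseteq)$ is $\mu$-cc in $W^*$. For $\rho>0$, the model $W[O^{>\rho}]$ is a $(\rho,\mu)$-model. By induction, $\mathbb O$ is therefore a $\rho$-closed forcing followed by a $\rho$-cc forcing. So $\mu$ has cofinality at least $\rho$ in $W[O]$. This holds for all $\rho$, so $\mu$ remains regular. Given $\langle u_\alpha:\alpha<\mu\rangle\in W^*$ in $\mathbb L$, there is consequently one $\rho>0$ with $u_\alpha^{>\rho}\in O$ for $\mu$ many $\alpha$. The set of those $\alpha$ is in $W[O^{>\rho}]$. By the $\rho$-cc there, two of the $u_\alpha$ have a common extension $u$ with $u^{>\rho}\in O$. Then $u\in\mathbb L$, proving the claim.

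By (F1) and its size, $\mathbb L$ is $\mu$-tame in every $\mu$-closed extension of $W^*$.

In $W^*$, let $\mathbb Q_\zeta$ consist of the sets $q$ of triples of grade $\kappa$, with coordinates below $\zeta$, such that $u\cup q\in\mathbb S$ for some $u\in O^*$. By (ii), we get the same set if we require $u\in O$. Thus, for $\zeta\ge\mu$,
$$\mathbb S_\zeta\simeq\mathbb O^**(\dot{\mathbb Q}_\zeta\times\dot{\mathbb L}).$$

We check inductively that these posets satisfy Definition 2.2, with $\mathbb L_\zeta=\mathbb L$. If $u\in O^*$, every $\mathbb L$-generic contains some $u^{>\rho}$. So (P3) implies the requirement in that definition. Conversely, an instance of that requirement for $q$ at $\zeta$ is forced by some $(g,u)\in G_\zeta^{>\kappa}\times O^*$. There are at most $\nu$ instances, so one $(g,u)\in G_\delta^{>\kappa}\times O^*$ serves for all. Each $u^{>\rho}$ is $\le^*$-equivalent to $u$. Hence $g\cup u\cup q$ satisfies (P3) for every $\rho$.

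The set $I$ includes $\mu$. It is adequate for $\mathbb Q_\delta$ by density. Indeed, if $u\cup q\in\mathbb S$ and $v\le^*u$, then $v\cup q\in\mathbb S$, and so some $t\in\mathbb S|I$ contains $v\cup(q|I)$.

Finally, take $\kappa$ members of $\mathbb S^{2,I}$. We may assume that all their components have the same restriction $u$ to $\mu$. Force with $\mathbb O^*$ below $u$. By Theorem 2.3(a), the grade-$\kappa$ parts of two of them have a common extension $(r,r')\in\mathbb Q_\delta^{2,I}$. Choose $v\le^*u$ with $v\cup r$ and $v\cup r'$ in $\mathbb S$. By (i) and (ii), we may take $v\supseteq u$. Then $(v\cup r,v\cup r')$ extends the two given pairs. This proves (3). ∎

### 4.3. The extension

Let $G$ be generic for $\mathbb P=\bigcup_\delta\mathbb P_\delta$. For $\kappa\in\mathcal K$ and $\delta=\hat\kappa^+$, all coordinates of grade at most $\kappa$ lie below $\delta$. Thus
$$\mathbb P\simeq\mathbb P_\delta^{>\kappa}*(\dot{\mathbb S}^\kappa_\delta\times\dot{\mathbb T}),$$
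where $\mathbb T$ is a $\kappa$-closed class forcing and $\mathbb S^\kappa_\delta$ is a $\kappa$-cc set forcing. Since $\kappa$ can be arbitrarily large, Easton's argument for class products [9, Chapter 15] shows that $V[G]\models\mathrm{ZFC}$. It also shows that every ${<}\kappa$-sequence of $V[G]$ lies in $V[G_{\hat\kappa^+}]$.

Each $\kappa\in\mathcal K$ remains regular, and cofinalities at least $\kappa$ remain at least $\kappa$. Hence each limit point $\nu$ remains a singular cardinal, and $\nu^+$ remains regular.

**Proposition 4.2.** *For every limit point $\nu$ of $\mathcal K$, the tree property holds at $\nu^+$ in $V[G]$.*

*Proof.* Suppose $T$ is a $\nu^+$-Aronszajn tree. Taking $\nu$ disjoint copies and relabelling, we may assume that its levels are the intervals $\Lambda_\alpha$. Choose $\delta\ge\nu^+$ with $T\in V[G_\delta]$. Let $\dot T$ be a $\mathbb P_\delta$-name for it that is forced to be either empty or an Aronszajn tree with these levels.

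Let $\theta=\operatorname{cf}^V(\nu)$. Choose $\kappa<\nu$ of successor type with $\mu=\kappa^->\theta$. In $V[G_\delta^{>\kappa}]$, the cardinal $\kappa$ is supercompact, $\operatorname{cf}(\nu)=\theta$, and $\nu^{<\theta}=\nu$. By Proposition 4.1 and Theorem 2.3(a), we may apply Theorem 3.1 there. Changing the generic if necessary, we obtain $\eta<\nu$ and a sequence $\langle Y_\alpha:\alpha<\nu^+\rangle\in V[G_\delta^{>\mu}]$ as in that theorem. Its terms are pairwise linked in $E(\mathbb S^\mu_\delta,\dot T)$.

Choose $\kappa_1<\nu$ of successor type with $\mu_1=\kappa_1^->\max(\eta,\kappa)$. The model $V[G_\delta]$ is a $\mu_1$-cc extension of $V[G_\delta^{>\mu_1}]$. So the latter contains a sequence $\langle Y'_\alpha:\alpha<\nu^+\rangle$ with
$$Y_\alpha\subseteq Y'_\alpha\subseteq\bigcup_{\beta\ge\alpha}\Lambda_\beta,\qquad|Y'_\alpha|<\mu_1.$$

Every edge of $E(\mathbb S^\mu_\delta,\dot T)$ is an edge of $E(\mathbb S^{\mu_1}_\delta,\dot T)$. Indeed, it is witnessed by some $p\in\mathbb P_\delta$ with $p^{>\mu}\in G$, and then $p^{>\mu_1}\in G$. So the $Y'_\alpha$ are pairwise linked in the latter graph.

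This contradicts Theorem 2.3(b), applied in $V[G_\delta^{>\kappa_1}]$ with $\tau=\nu^+$ and the $\mu_1$-tame poset $\mathbb S^{\mu_1}_\delta$. ∎

## 5. Proofs of the main theorems

**Proof of Theorem A.** Choose each $J_\kappa$ unbounded in $\hat\kappa^+$. Since $|H(\hat\kappa^+)|=\hat\kappa^+$, there is a map $\Phi$ on the coordinates whose restriction to $J_\kappa$ takes every value in $H(\hat\kappa^+)$ unboundedly often. For $\zeta\in J_\kappa$, let $\dot T_\zeta$ name the value of $\Phi(\zeta)$ if this is a $\mathbb P_\zeta$-name whose value is a $\kappa$-admissible tree. Otherwise let it name the empty tree.

Let $T\in V[G]$ be $\kappa$-admissible. Put $\nu=\hat\kappa$, and let $\rho$ be the next member of $\mathcal K$ above $\kappa$. Then $T\in V[G_{\nu^+}]$. Over $V[G_{\nu^+}^{>\rho}]$, it has a nice $\mathbb S^\rho_{\nu^+}$-name of size $<\rho$. Replace each condition $s$ in this name by some $p\in\mathbb P_{\nu^+}$ with $p^{\le\rho}=s$ and $p^{>\rho}\in G$. By $\rho$-closure, the resulting name belongs to $V$. It lies in $H(\nu^+)$, and is a $\mathbb P_\zeta$-name for $T$ for all large $\zeta<\nu^+$. The tree is already $\kappa$-admissible in those models $V[G_\zeta]$. Hence $T=T_\zeta$ for some $\zeta\in J_\kappa$, and $F_\zeta$ specializes it with $\kappa^-$ colours.

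In particular, every ordinal $\eta<\kappa$, viewed as a chain, is injected into $\kappa^-$ by some $F_\zeta$. Thus $\kappa=(\kappa^-)^+$ in $V[G]$. The uncountable cardinals of $V[G]$ are therefore exactly:

- the members of $\mathcal K$, which are successors of regular cardinals;
- the limit points $\nu$ of $\mathcal K$, which are singular;
- their successors $\nu^+$.

This proves (3), and Proposition 4.2 proves (2). We have also shown that all $\kappa$-Aronszajn trees are special for $\kappa\in\mathcal K$.

It remains to see that these trees exist. For $\omega_1$ this is Aronszajn's theorem. For $\kappa>\omega_1$, put $\mu=\kappa^-$ and $\delta=\hat\kappa^+$. Consider the intermediate model obtained from $V[G_\delta^{>\kappa}]$ by adjoining $O^*$ if $\kappa$ has limit type, and then the generic for $\mathbb Q_\delta$. It has no new ${<}\mu$-sequences and contains all $F_\zeta$ with $\zeta\in J_\kappa$. So it satisfies $\kappa=\mu^+$ and $\mu^{<\mu}=\mu$. By (F4), it contains a special $\kappa$-Aronszajn tree. This tree remains Aronszajn in $V[G]$, because $\kappa$ remains a cardinal. This proves (1). ∎

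**Proof of Theorem B.** Choose each $J_\kappa$ of size $\kappa$, and let the trees $T_\zeta$ for $\zeta\in J_\kappa$ list the ordinals below $\kappa$. The cardinals of the extension are the same as above, and Proposition 4.2 gives the tree property at every successor of a singular.

For large $\delta$, the poset $\mathbb S^\kappa_\delta$ now has size $\kappa$. Also $\kappa^{<\kappa}=\kappa$ in $V[G_\delta^{>\kappa}]$. For $\kappa=\omega_1$ this holds because $(2^\omega)^V$ has been collapsed to $\omega_1$ without adding reals. Counting nice names gives $2^{\kappa^-}=\kappa$ in $V[G]$.

Thus every singular cardinal $\nu$ is a strong limit, and $2^\nu=\nu^{\operatorname{cf}\nu}$. Choose $\kappa\in\mathcal K$ with $\operatorname{cf}^V(\nu)<\kappa<\nu$. Every function from $\operatorname{cf}\nu$ to $\nu$ has a nice $\mathbb S^\kappa_\delta$-name of size $<\kappa$. These names belong to $V$ and are subsets of a fixed set of size $\nu$ in $V$. There are at most $(2^\nu)^V=\nu^+$ of them, so GCH holds. ∎
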